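\documentclass[a4paper,12pt,reqno]{article}
\usepackage{latexsym,amsmath}

\newcommand{\rats}{\mathbf{Q}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\qlm}{Q_{\lambda,\mu}}
\newcommand{\wri}{\mathrm{wr}}
\newcommand{\AH}{\mathit{AH}}
\newcommand{\half}{{\textstyle\frac12}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{remark}{\par\smallskip\noindent\textbf{Remark.}\ }{\par\smallskip}
\newenvironment{example}{\par\smallskip\noindent\textbf{Example.}\ }{\par\smallskip}
\newenvironment{definition}{\par\smallskip\noindent\textbf{Definition.}\ }{\par\smallskip}
\newenvironment{notation}{\par\smallskip\noindent\textbf{Notation.}\ }{\par\smallskip}
\newenvironment{proof}[1][{Proof}]{\par\smallskip\noindent\textit{#1: }\ }{\hfill$\Box$\par\smallskip}

\begin{document}
\begin{center}
{\Large\bf The crossing number of satellites of adequate knots}
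\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1cm

\begin{abstract}
Let $S$ be a satellite of a non-trivial knot $K$, with winding number $w$ and wrapping number $\omega$. Two long-standing conjectures on crossing numbers assert that $c(S)>c(K)$ and that $c(S)\ge w^2c(K)$.

We prove both for every adequate companion $K$, and so for every alternating companion, with no restriction on the pattern. More precisely, $c(S)\ge\min(\omega,w+2)^2c(K)$. The proof lifts to Khovanov homology the expansion of a pattern in Jones--Wenzl idempotents. It gives an exact formula for the extreme homological degrees of $S$.
\end{abstract}

\section*{Introduction}

A satellite $S$ of a non-trivial knot $K$ is formed by placing a pattern, drawn in an annulus, along a diagram of $K$. The \emph{winding number} $w\ge0$ of the pattern is its algebraic intersection number with a meridian disc of the solid torus. The \emph{wrapping number} $\omega\ge1$ is its least geometric intersection number with such a disc. In the resulting picture each crossing of $K$ is replaced by at least $\omega^2$ crossings, but it has been hard to show that no other picture is much better.

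Problem 1.67 in Kirby's list \cite{Kirby} asks whether $c(S)>c(K)$ whenever the pattern is not the core. Problem 1.68 concerns the \emph{asymptotic crossing number}
\[
ac(K)=\inf\{c(S)/w^2: S\text{ a satellite of $K$ with winding number }w\ge1\},
\]
and the conjecture, which goes back to Freedman and He \cite{FH}, that $ac(K)=c(K)$. The strongest expectation is that $c(S)\ge\omega^2c(K)$, see \cite{HTW}.

For general companions Lackenby \cite{Lackenby} proved that $c(S)\ge c(K)/10^{13}$, and the work of Freedman and He gives $ac(K)\ge 2g(K)-1$, where $g$ is the genus. For adequate companions the degrees of the coloured Jones polynomials have given sharp or nearly sharp bounds for particular patterns. Kalfagianni and Lee \cite{KL} treat Whitehead doubles, Baker, Motegi and Takata \cite{BMT} treat Mazur doubles, and Kalfagianni and McConkey \cite{KMc} treat cables. A preprint of Jim\'enez Pascual \cite{JP} addresses the inequality $c(S)\ge c(K)$ for adequate $K$ by means of the Jones polynomial.

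We show here that if $K$ is adequate then
\[
c(S)\ \ge\ \min(\omega,w+2)^2\,c(K)
\]
for \emph{every} pattern. Thus $ac(K)=c(K)$, and $c(S)\ge4c(K)$ as soon as $\omega\ge2$, even when $w=0$. With a short additional argument for $\omega=1$ this settles both of the problems above for adequate knots, a class which contains all alternating knots.

The method has a parallel in the work of Hadji and Morton \cite{HM}. Their basis $\{\qlm\}$ of the Homfly skein of the annulus consists of eigenvectors of the meridian map, and it diagonalises the action of every framed companion at once. A pattern $P=\sum p_{\lambda,\mu}\qlm$ therefore gives a satellite with polynomial
\begin{equation}\label{eqn:HM}
\sum p_{\lambda,\mu}\,K_{\lambda,\mu}\,\langle\qlm\rangle ,
\end{equation}
in which the coefficients depend only on $P$ and the eigenvalues $K_{\lambda,\mu}$ only on $K$. In the $sl(2)$ case the basis reduces to a single sequence $Q_j$. For adequate $K$ the degree of the $j$th eigenvalue is a known quadratic function of $j$. The obstacle is that, for an unknown pattern, the leading terms of the sum may cancel.

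We overcome this by lifting the $sl(2)$ expansion to Khovanov homology. The pattern becomes a complex built from objects $Q_j$, the companion becomes a functor, and the sum becomes a spectral sequence. A suitable framing gives all the eigenvalues the same top homological degree. The second grading then shows that the corner of the spectral sequence cannot cancel.

The lifted basis and the companion functor are known from work of Queffelec and Rose \cite{QR}, Grigsby, Licata and Wehrli \cite{GLW}, and Hogancamp, Rose and Wedrich \cite{HRW}. The top homological degree of twisted parallels was studied by Sto\v si\'c \cite{Stosic}, Tagami \cite{Tagami}, and Ren and Willis \cite{RW}, and the vanishing statement in lemma \ref{parallel} is of the kind found there. The new step is the non-cancellation result, lemma \ref{functional}, which lets us pass from parallels to arbitrary patterns.

Section 1 sets out the homology theories, the objects $Q_j$ and the companion functors. Section 2 contains the calculations for twists and for parallels of an adequate diagram. In section 3 we find the extreme degrees for any satellite, deduce the bounds on crossing numbers, and say what is left open.

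\section{The skein models}

All vector spaces are over $\rats$. Diagrams carry the blackboard framing.

\subsection{The plane}

A \emph{state} $\sigma$ of a link diagram $E$ with $n$ crossings is a choice of the $0$- or $1$-smoothing at each crossing. At a positive crossing the oriented smoothing is the $0$-smoothing, and at a negative crossing it is the $1$-smoothing. Write $E_\sigma$ for the resulting system of circles and $|\sigma|$ for the number of $1$-smoothings.

Khovanov's complex \cite{Khovanov} has a generator for each labelling of the circles of each $E_\sigma$ by $1$ or $x$. Its differential merges circles by the product in $\rats[x]/(x^2-t)$ and splits them by
\[
1\mapsto 1\otimes x+x\otimes 1,\qquad x\mapsto x\otimes x+t\,1\otimes1 .
\]
We take $t=0$ unless otherwise stated, and write $H(E)$ for the homology. As in \cite{Viro} we use gradings which need no orientation, namely the \emph{homological degree} and the \emph{label degree}
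\[
h=|\sigma|-\half n,\qquad \ell=\#\{\text{labels }1\}-\#\{\text{labels }x\}.
\]
When $E$ is oriented, with writhe $\wri(E)$, the usual invariant gradings are $h+\frac12\wri(E)$ and $h+\ell+\frac32\wri(E)$. Hence $H(E)$ is an invariant of the framed link, and a positive curl changes $(h,\ell)$ by $(-\frac12,-1)$. Switching all crossings dualises the complex and changes the sign of $h$.

\begin{notation}
A superscript refers to $h$. We write $\max H(E)$ and $\min H(E)$ for the largest and smallest $h$ with $H^h(E)\ne0$.
\end{notation}

For any oriented diagram with $n_+$ positive and $n_-$ negative crossings the invariant homological grading lies between $-n_-$ and $n_+$. So every diagram of the link $L$ represented by $E$ has
\begin{equation}\label{eqn:signed}
n_+\ge\max H(E)+\half\wri(E),\qquad n_-\ge-\min H(E)-\half\wri(E),
\end{equation}
and in particular
\begin{equation}\label{eqn:span}
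c(L)\ge\max H(E)-\min H(E).
\end{equation}

When $t=1$ the homology has Lee's basis $\{\alpha_o\}$, indexed by the orientations $o$ of $E$, \cite{Lee}. The element $\alpha_o$ has $h=-\frac12\wri(E)$, where the writhe is calculated using $o$. There is a spectral sequence from $H(E)$ to this homology, whose differentials all raise $h$ by $1$, \cite{Rasmussen}.

\subsection{Adequate diagrams}

Call a diagram \emph{$1$-adequate} if, in the state with all smoothings equal to $1$, the two arcs at each crossing lie on different circles. It is \emph{adequate} if both it and its mirror image are $1$-adequate. A knot is adequate if it has an adequate diagram. Reduced alternating diagrams are adequate, \cite{LT}.

The next lemma combines observations from \cite{LT} and \cite{Patterns}.

\begin{lemma}\label{adequate}
Let $D$ be a $1$-adequate knot diagram with $c$ crossings, whose all-$1$ state has $b$ circles, and let $D^j$ be its $j$-string parallel. Then $\max H(D^j)=\frac12cj^2$, and the largest label degree occurring in this homological degree is $bj$. If the knot is non-trivial then $b\le c$.
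\end{lemma}

\begin{proof}
The diagram $D^j$ is $1$-adequate, with $cj^2$ crossings and $bj$ circles in its all-$1$ state, \cite{LT}. Each component of the differential into this state splits a circle, so every term in its image has a label $x$. The generator with all labels $1$ is therefore non-zero in homology. It has the largest possible $h$, and the largest $\ell$ for this $h$.

The state surface, made of $b$ discs and $c$ twisted bands, is a connected surface spanning the knot. Its Euler characteristic $b-c$ is at most $0$ unless it is a disc.
\end{proof}

By (\ref{eqn:span}) it follows that an adequate diagram of $K$ has exactly $c(K)$ crossings.

\subsection{The annulus}

A \emph{pattern} is a non-empty link diagram $P$ in the annulus $A$. Each circle in a state of $P$ is either trivial or essential in $A$. The \emph{weight} of a generator is the number of essential circles labelled $1$ minus the number labelled $x$. The differential never increases weight. Its weight-preserving part defines the \emph{annular Khovanov homology} $\AH(P)=\bigoplus\AH^h_k(P)$, where $k$ is the weight, \cite{APS}. This is an invariant of framed links in the solid torus. It behaves like $H$ under curls and mirror images, so far as $h$ is concerned.

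The weight filtration gives a spectral sequence from $\AH(P)$ to $H(P)$, again with differentials which raise $h$ by $1$. Lee's basis then shows that, for any orientation of $P$,
\begin{equation}\label{eqn:lee}
\max\AH(P)\ge-\half\wri(P).
\end{equation}

\begin{definition}
The \emph{annular degree} $m(P)$ is the largest $k$ with $\AH_k(P)\ne0$.
\end{definition}

If $P$ is a closed $j$-braid then only the oriented state has $j$ essential circles, and all other states have fewer. In this case $m(P)=j$, and $\AH_j(P)$ is $1$-dimensional, lying in degree $-\frac12\wri(P)$.

\subsection{Surfaces over the annulus}

The skein of the annulus is replaced by Bar-Natan's category $\CB$, \cite{BarNatan}. Its basic objects are systems of disjoint circles in $A$. Morphisms are linear combinations of cobordisms embedded in $A\times I$, up to isotopy, which may carry dots. They are subject to the following local relations.
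\begin{itemize}
\item A sphere has the value $0$, and a sphere with one dot has the value $1$.
\item A cobordism with two dots on one component is $0$.
\item A cobordism with a neck is the sum of the two cobordisms given by cutting the neck and placing a dot on one of the two new discs.
\end{itemize}
The \emph{degree} of a cobordism is its Euler characteristic minus twice the number of dots. We include in $\CB$ all formal direct sums and images of idempotents.

The states of a pattern $P$, together with the saddles between them and the usual signs, form a complex $[P]$ in $\CB$, graded by $h$. Labelling circles and keeping the weight-preserving part of each cobordism map gives a linear functor $W$ from $\CB$ to vector spaces graded by weight. The homology of $W[P]$ is $\AH(P)$. A dot on an essential circle lowers weight, and so is sent to zero by $W$.

\subsection{The basis objects $Q_j$}

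Write $Z_j$ for the system of $j$ concentric essential circles. The local relations show that adding a trivial circle to a system gives an object isomorphic to the sum of two copies of that system. A system with $j$ essential circles is thus isomorphic to a sum of copies of $Z_j$.

By cutting necks and removing spheres, any morphism $Z_i\to Z_j$ becomes a combination of dotted incompressible surfaces. Such a surface in the solid torus $A\times I$ is a union of annuli, and is given by rotating a Temperley--Lieb diagram around the axis; see also \cite{HRW}. The space of morphisms $Z_i\to Z_j$ is therefore finite-dimensional, and lies in degrees $\le0$. Its degree $0$ part is spanned by undotted diagrams. These compose as in the Temperley--Lieb category with loop value $2$, since a torus has the value $2$.

Call a morphism $Z_i\to Z_j$ \emph{negative} if its degree $0$ part is zero. The negative morphisms form an ideal, which is killed by $W$, and negative endomorphisms are nilpotent.

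\begin{definition}
Let $f_j$ be the Jones--Wenzl idempotent on $j$ strings, regarded as an endomorphism of $Z_j$, and let $Q_j$ be its image in $\CB$.
\end{definition}

The Temperley--Lieb category with loop value $2$ is semisimple over $\rats$, with simple objects given by the idempotents $f_j$. Hence $Z_j$ is a sum of objects $Q_i$ with $i\le j$, and $1-f_j$ is a sum of morphisms which factor through $Z_{j-2}$. Every morphism $Q_i\to Q_j$ with $i\ne j$ is negative, while every endomorphism of $Q_j$ is a scalar plus a negative morphism. The space $W(Q_j)$ has weights at most $j$, and its weight $j$ part is $1$-dimensional.

\begin{remark}
The classes of these objects satisfy $Q_1Q_j=Q_{j+1}+Q_{j-1}$. They are the eigenvectors of the meridian map in the Kauffman bracket skein of the annulus, and form the $sl(2)$ version of the basis in \cite{HM}. The next lemma is the counterpart of expanding a pattern in that basis.
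\end{remark}

\begin{lemma}\label{reduced}
The complex $[P]$ is homotopy equivalent to a bounded complex $M$ whose terms are finite sums of objects $Q_j$ and whose differential has only negative entries. The top degree of $M$ is $\max\AH(P)$. The largest $j$ for which $Q_j$ occurs is $m=m(P)$, and the number of copies of $Q_m$ in $M^p$ is $\dim\AH^p_m(P)$.
\end{lemma}

\begin{proof}
Write each term of $[P]$ as a sum of objects $Q_j$. An entry of the differential which is not negative is a non-zero scalar plus a nilpotent, and so is invertible. Gaussian elimination \cite{Fast} removes its source and target without changing the homotopy type. After finitely many such steps we reach $M$.

The differential of $W(M)$ is zero, so $\AH^p(P)\cong W(M^p)$. The remaining statements follow from the description of $W(Q_j)$.
\end{proof}

\subsection{The companion functors}

Let $E$ be a knot diagram. For a pattern or a system of circles $P$ write $E(P)$ for the diagram given by placing $P$ along $E$, with the crossings of $P$ kept away from those of $E$. A cobordism in $A\times I$ from $a$ to $a'$ is carried in the same way to a link cobordism from $E(a)$ to $E(a')$.

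A dotted link cobordism can be presented as a movie whose steps are isotopies, births, deaths, saddles and dots, and each step induces a chain map. We use two standard facts about these maps.
\begin{itemize}
\item[(a)] Isotopic movies induce homotopic maps up to sign, \cite{Jacobsson,BarNatan}. This holds for Bar-Natan's formal complexes, in the plane or in the annulus \cite{GLW}, so the same sign serves for $t=0$, for $t=1$, and for $\AH$ where this is defined. Moving a dot along a component also changes the map by at most a sign, up to homotopy.
\item[(b)] When $t=1$ a dot multiplies each $\alpha_o$ by $\pm1$. Any other step sends $\alpha_o$ to a sum, over the orientations of that cobordism which extend $o$, of non-zero multiples of the corresponding Lee generators, \cite[\S\S2, 4]{Rasmussen}.
\end{itemize}

The following lemma is a version of the cabling functor in \cite{GLW,HRW}. We include a proof, which fixes the signs by Lee's basis in the manner of Sano \cite{Sano}.

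\begin{lemma}\label{functor}
For each $r$ the assignment $a\mapsto H^r(E(a))$ extends to a linear functor $F^r_E$ on $\CB$, which agrees up to sign with the usual map on each cobordism. A morphism of degree $d$ changes label degree by $d$. When $E$ lies in the annulus, $a\mapsto\AH^r_k(E(a))$ extends to a functor in the same way.
\end{lemma}

\begin{proof}
Colour the complement of each system $a\subset A$, and of each cobordism in $A\times I$, alternately black and white, with white next to the outer boundary of $A$. Orient circles and cobordisms as the boundary of the black part. Fix a Lee generator $\alpha_a$ for the resulting orientation of $E(a)$.

By (b) we can choose the sign of the map for each step from $a$ to $a'$, including each dot, so that at $t=1$ the coefficient of $\alpha_{a'}$ in the image of $\alpha_a$ is positive. A movie with no closed components has only one orientation which extends the chosen orientations of its ends. Its coefficient is thus the product of the coefficients of its steps, and is positive. Two isotopic movies without closed components then induce equal maps, since the sign in (a) must be $+1$.

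Any isotopy of dotted cobordisms in $A\times I$ is a sequence of changes to short segments of a movie. These are level-preserving isotopies, movements of a dot, exchanges in height of two critical points, and creations or cancellations of a pair of critical points. None of these segments need contain a closed component, so the maps depend only on the isotopy class.

The relations which set a sphere or a pair of dots to zero are unaffected by signs. For the other two relations we may use a small split circle. Let $\beta$, $\delta$ and $\xi$ be its birth, death and dot maps with our choice of signs. Then
\[
\delta\beta=0,\qquad \delta\xi\beta=\varepsilon,\qquad \xi\beta\delta+\beta\delta\xi=\varepsilon,
\]
where $\varepsilon=\pm1$ is the product of the three signs. At $t=1$ the map $1+\xi$ doubles the chosen Lee generator and kills the one in which the small circle is reversed. Hence $\delta(1+\xi)\beta\,\alpha_a$ is a positive multiple of $\alpha_a$, and $\varepsilon=1$. All the relations of $\CB$ therefore hold, and the functor extends to sums and images of idempotents.

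Finally, the writhe of $E(a)$ is $0$ or $\wri(E)$ according as $a$ has an even or odd number of essential circles. This parity is preserved by cobordisms, so the statement about gradings follows from the usual one.
\end{proof}

\section{Calculations with satellites}

\subsection{A spectral sequence}

The next lemma takes the place of formula (\ref{eqn:HM}).

\begin{lemma}\label{ss}
Let $C$ be any complex in $\CB$ which is homotopy equivalent to $[P]$. There is a spectral sequence converging to $H^{p+r}(E(P))$ whose second page has the group
\[
H^p\bigl(F^r_E(C)\bigr)
\]
in position $(p,r)$. Its differential $d_i$ goes from $(p,r)$ to $(p+i,r-i+1)$. The same holds for $\AH_k$ when $E$ lies in the annulus.
\end{lemma}

\begin{proof}
Filter the complex of $E(P)$ by the homological degree $p$ of the state $\sigma$ at the crossings of $P$. The first page is the sum of the groups $H^r(E(P_\sigma))$, and $d_1$ is made up of the usual saddle maps along the edges of the cube of states.

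Each saddle map differs from the one in lemma \ref{functor} by a sign. Both families of maps commute around every square face, and the composites are non-zero at $t=1$, by (b). The product of the four signs around each face is thus $1$, and the signs can be absorbed by rescaling the vertices of the cube. The first page is then $F^r_E[P]$. A linear functor preserves homotopy equivalences, so we may use $C$ to calculate the second page.
\end{proof}

\begin{corollary}\label{corner}
Suppose that $C^p=0$ for $p>p_0$, and that $F^r_E(C^p)=0$ for all $p$ and all $r>0$. Then $H^h(E(P))=0$ for $h>p_0$, and
\[
H^{p_0}(E(P))\cong\mathrm{coker}\bigl(F^0_E(C^{p_0-1})\to F^0_E(C^{p_0})\bigr).
\]
When $C=[P]$ this isomorphism preserves label degree.
\end{corollary}

\begin{proof}
The second page lies in the quadrant $p\le p_0$, $r\le0$, so no later differential meets the corner $(p_0,0)$. When $C=[P]$ the isomorphism is induced by the inclusion of the last step of the filtration.
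\end{proof}

\subsection{Twisting a pattern}

Let $U_n$ be the core of the annulus with $n$ positive curls, or $-n$ negative curls if $n<0$. The pattern $\theta^nP=U_n(P)$ is the result of giving $P$ a total of $n$ full twists. In the skein each $Q_j$ is an eigenvector of $\theta$. We need the corresponding fact for the largest $Q_j$ in a pattern.

\begin{lemma}\label{twist}
Let $m=m(P)$. Then $m(\theta^nP)=m$, and
\[
\AH_m^{\,p-nm^2/2}(\theta^nP)\cong\AH_m^p(P)\quad\text{for all }p.
\]
\end{lemma}

\begin{proof}
The pattern $U_n(Z_j)$ is isotopic to a closed $j$-braid, and has writhe $nj^2$ in the braid orientation. Its annular homology thus has weights at most $j$, and in weight $j$ it is $1$-dimensional, of degree $-\frac12nj^2$.

Apply lemma \ref{ss} with $E=U_n$ to the complex $M$ of lemma \ref{reduced}. In weights $k>m$ every term vanishes. In weight $m$ the objects $Q_j$ with $j<m$ contribute nothing, and each copy of $Q_m$ contributes one dimension, in the row $r=-\frac12nm^2$. A negative endomorphism of $Q_m$ is nilpotent, and so acts as zero on this $1$-dimensional space. The second page therefore consists of a single row, with dimension $\dim\AH^p_m(P)$ in column $p$.
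\end{proof}

\subsection{Parallels of an adequate diagram}\label{sect2.3}

\begin{notation}
Let $D$ be a $1$-adequate diagram of a non-trivial knot, with $c$ crossings and with $b$ circles in its all-$1$ state. Put $\chi=b-c$, so that $\chi\le0$ by lemma \ref{adequate}. Let $D_+$ be the diagram $D$ with $c$ positive curls added, and write $F^r=F^r_{D_+}$.

Let $L_j\subset F^0(Z_j)$ be the sum of the images of $F^0(g)$ over all morphisms $g:Z_i\to Z_j$ with $i<j$. This subspace is homogeneous for the label degree.
\end{notation}

The framing of $D_+$ is chosen so that the twists exactly offset the quadratic growth in lemma \ref{adequate}.

\begin{lemma}\label{parallel}
For each $j\ge0$ we have $F^r(Z_j)=0$ when $r>0$. The quotient $F^0(Z_j)/L_j$ is non-zero, and its largest label degree is $j\chi$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$ the diagram is empty and the result is clear.

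Let $B$ be the closure of the $j$-braid $(\sigma_1\cdots\sigma_{j-1})^{-cj}$, consisting of $c$ negative full twists. It has $cj(j-1)$ crossings. Put $p_0=\frac12cj(j-1)$. The $j$-string parallel of a positive curl is a positive full twist together with a positive curl on each string. As a framed link, $D_+(B)$ is therefore $D^j$ with $cj$ positive curls. Lemma \ref{adequate} shows that
\begin{equation}\label{eqn:top}
\max H(D_+(B))=\half cj^2-\half cj=p_0,
\end{equation}
and that the largest label degree in $H^{p_0}(D_+(B))$ is $bj-cj=j\chi$.

All crossings of $B$ are negative, so the top term of $[B]$ is the oriented state $Z_j$, in degree $p_0$. Every other state has fewer than $j$ essential circles. By induction $F^r([B]^p)=0$ for $p<p_0$ and $r>0$. For $r>0$ the group $F^r(Z_j)$ in position $(p_0,r)$ of the spectral sequence then meets no non-zero differential, and survives in $H^{p_0+r}(D_+(B))$. It is zero, by (\ref{eqn:top}).

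Corollary \ref{corner} now identifies $H^{p_0}(D_+(B))$ with the quotient of $F^0(Z_j)$ by the images of the saddles from the states of degree $p_0-1$. It remains to check that these images span $L_j$.

Each of these states consists of $j-2$ essential circles and one trivial circle, so the images lie in $L_j$. The saddle turns the trivial circle into two adjacent circles of $Z_j$, and every adjacent pair occurs. Conversely, a dotted Temperley--Lieb diagram $Z_i\to Z_j$ with $i<j$ contains a cup joining two adjacent circles of $Z_j$. The corresponding annulus is a birth, possibly dotted, followed by one of these saddles. The morphism thus factors through that saddle.
\end{proof}

We can now show that each $Q_j$ carries a class which no negative morphism can reach. This is the one place where we use the inequality $\chi\le0$.

\begin{lemma}\label{functional}
For each $j$ there is a non-zero linear map $\varphi_j:F^0(Q_j)\to\rats$ such that $\varphi_j\circ F^0(f)=0$ for every $i$ and every negative morphism $f:Q_i\to Q_j$.
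\end{lemma}

\begin{proof}
By lemma \ref{parallel} we can choose a non-zero linear map $\varphi_j:F^0(Z_j)\to\rats$ which vanishes on $L_j$ and on all label degrees other than $j\chi$. The image of $F^0(1-f_j)$ lies in $L_j$, so $\varphi_j$ is non-zero on the summand $F^0(Q_j)$.

It is enough to prove that $\varphi_j(F^0(f)y)=0$ for every negative $f:Z_i\to Z_j$ and every homogeneous $y\in F^0(Z_i)$. We fix $j$ and use induction on $i$. If $i<j$ then $F^0(f)y\in L_j$, as required. Suppose then that $i\ge j$.

If $y$ has label degree at most $i\chi$, then every term of $F^0(f)y$ has label degree less than $i\chi$. Since $i\chi\le j\chi$, it is killed by $\varphi_j$.

If $y$ has label degree greater than $i\chi$, then $y\in L_i$ by lemma \ref{parallel}. So $y$ is a sum of elements $F^0(g)y'$ with $g:Z_{i'}\to Z_i$ and $i'<i$. Each composite $fg$ is negative, and $\varphi_j(F^0(fg)y')=0$ by induction.
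\end{proof}

\section{Extreme degrees and crossing numbers}

The calculations above determine the top homological degree for any pattern.

\begin{theorem}\label{main}
Let $D$ be a $1$-adequate diagram of a non-trivial knot, with $c$ crossings. For every pattern $P$ we have
\[
\max H(D(P))=\max\AH(\theta^{-c}P).
\]
If $D$ is adequate then also $\min H(D(P))=\min\AH(\theta^{c}P)$.
\end{theorem}

\begin{proof}
Put $P'=\theta^{-c}P$, so that $D(P)$ and $D_+(P')$ represent the same framed link. Let $M$ be the complex given by lemma \ref{reduced} for $P'$. Its top degree is $p_0=\max\AH(P')$.

By lemma \ref{parallel} the functor $F^r$ vanishes on every $Q_j$ when $r>0$. Corollary \ref{corner} then shows that $H^h(D(P))=0$ for $h>p_0$, and that
\[
H^{p_0}(D(P))\cong\mathrm{coker}\bigl(F^0(M^{p_0-1})\to F^0(M^{p_0})\bigr).
\]
Choose a summand $Q_j$ of $M^{p_0}$. Projection to $F^0(Q_j)$, followed by $\varphi_j$, is a non-zero linear map on $F^0(M^{p_0})$. All entries of the differential of $M$ are negative, so by lemma \ref{functional} this map vanishes on the image of $F^0(M^{p_0-1})$. The cokernel is therefore non-zero.

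The second statement follows by applying the first to the mirror images of $D$ and $P$.
\end{proof}

\begin{remark}
The theorem fails for the crossingless diagram of the unknot, where $\chi=1$. If $P$ is the closure of the $2$-braid $\sigma_1$ then $M$ has the form $Q_2\to Q_0$, in degrees $-\frac12$ and $\frac12$, while $\max H(P)=-\frac12$.
\end{remark}

\subsection{The asymptotic crossing number}

For the winding number we get separate bounds on the crossings of each sign.

\begin{theorem}\label{winding}
Let $K$ be a non-trivial knot with an adequate diagram having $c_+$ positive and $c_-$ negative crossings. Let $S$ be any oriented satellite knot or link of $K$, with winding number $w$. Then every diagram of $S$ has at least $w^2c_+$ positive crossings and at least $w^2c_-$ negative crossings. In particular $c(S)\ge w^2c(K)$.
\end{theorem}

\begin{proof}
Let $D$ be the adequate diagram, and represent $S$ by $E=D_+(P')$ for a suitable pattern $P'$. Since $\wri(D_+)=2c_+$ we have $\wri(E)=\wri(P')+2w^2c_+$. Theorem \ref{main} and (\ref{eqn:lee}) give
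\[
\max H(E)+\half\wri(E)=\max\AH(P')+\half\wri(P')+w^2c_+\ \ge\ w^2c_+ .
\]
The bound on positive crossings follows from (\ref{eqn:signed}). Mirror images give the bound on negative crossings, and $c(K)=c_++c_-$.
\end{proof}

\begin{corollary}
Every non-trivial adequate knot $K$ has $ac(K)=c(K)$. For each $w\ge1$ the least crossing number of a satellite knot of $K$ with winding number $w$ lies between $w^2c(K)$ and $w^2c(K)+w-1$.
\end{corollary}

\begin{proof}
Theorem \ref{winding} gives the lower bound. For the upper bound place the closure of $\sigma_1\cdots\sigma_{w-1}$ along a minimal diagram of $K$.
\end{proof}

\subsection{Arbitrary patterns}

Theorem \ref{winding} says nothing when $w=0$. The annular degree gives a bound which covers this case also.

\begin{theorem}\label{annular}
Let $S$ be a satellite of a non-trivial adequate knot $K$, with pattern $P$ and any framing. Put $m=m(P)$, and let $p_+$ and $p_-$ be the largest and smallest homological degrees in $\AH_m(P)$. Then
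\[
c(S)\ \ge\ m^2c(K)+p_+-p_- .
\]
\end{theorem}

\begin{proof}
By lemma \ref{twist} neither $m$ nor $p_+-p_-$ is altered by twisting $P$. We may thus assume that $S$ is given by $D(P)$, where $D$ is adequate with $c=c(K)$ crossings. Theorem \ref{main} and lemma \ref{twist} show that
\begin{eqnarray*}
\max H(D(P))&=&\max\AH(\theta^{-c}P)\ \ge\ p_++\half cm^2,\\
\min H(D(P))&=&\min\AH(\theta^{c}P)\ \le\ p_--\half cm^2.
\end{eqnarray*}
Now use (\ref{eqn:span}).
\end{proof}

To estimate $m$ we quote two results from gauge theory.
\begin{itemize}
\item[(c)] Consider the connected orientable surfaces in the solid torus which are bounded by a meridian and are transverse to $P$. Let $N$ be the least value of $2g+n$, where $g$ is the genus of the surface and $n$ is the number of points in which it meets $P$. Then $\AH_N(P)\ne0$. This combines the non-vanishing theorem of Xie and Zhang \cite{XZ} for annular instanton homology with the weight-preserving spectral sequence of Xie \cite{Xie}.
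\item[(d)] A knot whose reduced Khovanov homology has rank $1$ is trivial, by Kronheimer and Mrowka \cite{KM}.
\end{itemize}

\begin{theorem}\label{final}
Let $S$ be a satellite knot of a non-trivial adequate knot $K$, with winding number $w$ and wrapping number $\omega\ge1$. Then
\[
c(S)\ \ge\ \min(\omega,w+2)^2\,c(K).
\]
Moreover $c(S)>c(K)$ unless the pattern is isotopic to the core.
\end{theorem}

\begin{proof}
A surface in (c) with $g=0$ is a meridian disc, and has $n\ge\omega$. A surface with $g\ge1$ has $2g+n\ge w+2$. Hence $m(P)\ge\min(\omega,w+2)$, and the inequality follows from theorem \ref{annular}. When $\omega\ge2$ it gives $c(S)\ge4c(K)>c(K)$.

Suppose that $\omega=1$, and draw $P$ as the core with a knot $J$ tied in it locally. Every state has exactly one essential circle. So $m=1$, the only weights are $\pm1$, and each of $\AH_1(P)$ and $\AH_{-1}(P)$ is a copy of the reduced Khovanov homology of $J$. If $c(S)=c(K)$ then $p_+=p_-$ by theorem \ref{annular}, and $\AH(P)$ lies in a single homological degree. The spectral sequences leading from $\AH(P)$ to Lee's homology then have no non-zero differentials, so $\dim\AH(P)=2$. By (d) the knot $J$ is trivial.
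\end{proof}

\subsection{Examples and limitations}

Theorem \ref{main} often gives the extreme degrees explicitly.

\begin{example}
Let $P$ be the closure of the $2$-braid $\sigma_1^k$. Then $\max\AH(P)=\frac12|k|$. For $k\le0$ this degree comes from the oriented state, for $k=1$ from the remark after theorem \ref{main}, and for $k\ge2$ from $1$-adequacy. The $(2,q)$-cable of a non-trivial adequate knot is $D_+(P)$ with $k=q-4c_+$. In the usual grading, its rational Khovanov homology therefore has extreme homological degrees
\[
\max(q,4c_+)\qquad\text{and}\qquad\min(q,-4c_-).
\]
\end{example}

For adequate companions, theorem \ref{final} proves the full inequality $c(S)\ge\omega^2c(K)$ whenever $\omega\le w+2$, and so for all patterns with $\omega\le3$. We have not proved it for every pattern. Theorem \ref{annular} reduces it to the equality $m(P)=\omega$, which is the conjecture on annular Khovanov homology studied in \cite{Martin} and does not involve $K$.

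The original definition in \cite{FH} counts only the crossings of one component of a two-component satellite over the other. This gives a number which is at most $ac(K)$ as defined here, and our argument does not determine it. Nor does the argument settle the two problems for companions which are not adequate, since lemma \ref{parallel} relies on knowing the top degree of every parallel of the companion exactly.

\end{document}
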